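\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{eg}[thm]{Example}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
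\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Bun}{Bun}

\begin{document}
\title{Generalized Kuga-Satake theory over function fields: freeness of the geometric motivic Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Background and motivation}
The Kuga-Satake construction passes from a K3 surface, whose cohomology is governed by an orthogonal group, to an abelian variety, whose cohomology is governed by a spin group. Patrikis (\cite[Conjecture 1.2]{patrikis1}) has proposed that this is a general feature of motives: a representation of the motivic Galois group should lift through any surjection $\tH \to H$ whose kernel is a central torus, subject to a parity condition at real places. Behind his conjecture is Serre's question (\cite[8.3]{serre}) whether the derived motivic Galois group is simply connected. Serre also asks (\cite[8.8]{serre}) whether exceptional groups occur as motivic Galois groups.

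The first question is about enlarging a given quotient, and the second is about the existence of quotients. In Galois theory these are two special cases of the embedding problem, and solving all embedding problems is the way to determine a Galois group. In this paper we carry this out for the geometric part of the motivic Galois group of a function field in one variable.

Throughout, $k$ is an algebraically closed subfield of $\CC$, and $K$ is the function field of a smooth projective connected curve $C/k$. A local system on a $k$-variety means a local system on its complex points.
\begin{defn}\label{geomdef}
A local system $L$ of $\Qb$- or $\CC$-vector spaces on a smooth connected $k$-variety $U$ is \textit{geometric} if there are a dense open $U' \subset U$ and a smooth projective $f \colon Y \to U'$ such that every simple subquotient of $L|_{U'}$ occurs in the cohomology sheaves of $f$.
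\end{defn}
Fix a tangential base point on $C$. The geometric $\Qb$-local systems on variable open sets $U \subset C$ form a neutral Tannakian category, and we write $\Pi_K$ for its group. A homomorphism $\Pi_K \to H$ to a linear algebraic group over $\Qb$ is thus a homomorphism $\pi_1(U) \to H(\Qb)$, for small $U$, that is geometric in a faithful representation of $H$. It is surjective when the image of $\pi_1(U)$ is Zariski dense. By a theorem of Jacobsen (\cite{jacobsen}), $\Pi_K$ is the kernel of the map from Nori's motivic Galois group of $K$ to that of $k$, with coefficients extended to $\Qb$. We will use only the elementary definition.

One restriction on $\Pi_K$ has long been known. Let $\mc{C}$ be the class of linear algebraic groups over $\Qb$, connected or not, whose radical is unipotent. By Deligne (\cite[4.2.9]{hodge2}), every algebraic quotient of $\Pi_K$ lies in $\mc{C}$.
\begin{question}\label{question}
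Given a surjection $\tH \to H$ of groups in $\mc{C}$ and a surjection $\rho \colon \Pi_K \to H$, is there a surjection $\tilde{\rho}$ completing the diagram
\[
\xymatrix{
& \tH \ar[d] \\
\Pi_K \ar@{-->}[ur]^{\tilde{\rho}} \ar[r]_{\rho} & H\,?
}
\]
\end{question}
For finite groups the answer is yes, by Douady's theorem (\cite{douady}) that the absolute Galois group of $K$ is free. The analogous statement for differential Galois groups is Matzat's conjecture, now also a theorem (\cite{bhhw}, \cite{feng-wibmer}). In those theories one can construct objects with freely chosen monodromy. Geometric local systems are much scarcer: each $U$ carries only countably many, and they need not be dense in the character variety (\cite{landesman-litt}).

Two parts of Question \ref{question} have received most of the attention. The first is the case where $H$ is trivial and $\tH$ is simple. Hypergeometric local systems supply the classical types (\cite{beukers-heckman}), Dettweiler-Reiter (\cite{dettweiler-reiter}) supply $G_2$, and Yun (\cite{yun}) supplies $G_2$, $E_7$ and $E_8$. The list of types was recently completed by Kr\"amer-Litt-Maculan (\cite{klm}), who construct $E_6$ and also give an example of type $F_4$. The second is the Kuga-Satake case, where the kernel is finite and central. Patrikis (\cite{patrikis1}, \cite{patrikis2}) treats certain rigid $\rho$, and F{\ae}rgeman (\cite{faergeman}) gives an argument, through tamely ramified geometric Langlands, for irreducible rigid local systems with any connected reductive structure group. Without rigidity, this case is essentially the question of Langer-Simpson (\cite{langer-simpson}) on tensor factors of geometric local systems.

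To state our result, recall from \cite{wibmer} the \textit{free pro-$\mc{C}$ group} on a set $X$. It is a projective limit $\Gamma$ of groups in $\mc{C}$, with a map $X \to \Gamma(\Qb)$, such that the surjections $\Gamma \to H \in \mc{C}$ correspond exactly to the maps $X \to H(\Qb)$ that send almost every element to $1$ and generate a Zariski dense subgroup.
\begin{thm}\label{main}
Question \ref{question} always has an affirmative answer. Moreover, $\Pi_K$ is the free pro-$\mc{C}$ group on a set of cardinality $|k|$.
\end{thm}
Informally, Deligne's restriction is the only one. The function field forms of both of Serre's questions are contained in the theorem:
\begin{cor}\label{structure}
Up to isomorphism, $\Pi_K$ depends only on the cardinality of $k$. Its algebraic quotients are exactly the groups in $\mc{C}$. The maximal reductive quotient of its identity component is a product of simply connected almost simple groups, in which every Dynkin type occurs $|k|$ times.
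\end{cor}
The proof has three parts. In \S\ref{trace} we show that a local system on a curve is geometric if it is isolated by numerical conditions of a rather general kind. We reduce modulo $p$, use L. Lafforgue's theorem to single it out by a Hecke operator, and recognize the diagonal of that operator as a point count on a variety in characteristic zero. In \S\ref{models} we apply this to construct, for every simple Lie algebra $\mf{g}$, a geometric local system whose monodromy group is the full group $\Aut(\mf{g})$ and whose component cover has genus zero. The genus zero condition allows such a local system to be adapted to an arbitrary embedding problem, and we do this in \S\ref{mainsection}. We stress that our results concern $\Pi_K$. We do not prove the conjecture of \cite{patrikis1} for individual motives over a number field; see Remark \ref{limits}.

\section{Isolated local systems and the trace formula}\label{trace}
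In this section local systems have complex coefficients. We use the following standard facts.
\begin{itemize}
\item[(G1)] On curves, geometric local systems are stable under tensor operations, subquotients, non-constant pull-back and finite \'etale push-forward. In particular, one can check that a local system is geometric on a finite \'etale cover.
\item[(G2)] A semisimple geometric local system is defined over $\Qb$ and has quasi-unipotent local monodromies. Its algebraic monodromy group has semisimple identity component.
\item[(G3)] Let $g \colon Z \to W$ be a morphism of $k$-varieties, and let $\mc{F}$ be a tensor product of pull-backs to $Z$ of semisimple geometric local systems on curves. Then each $\mr{R}^b g_! \mc{F}$ is a geometric local system on a dense open subset of $W$.
\end{itemize}
For (G3), stratify $Z$ so that $\mc{F}$ is a summand of a smooth projective direct image. This reduces us to constant $\mc{F}$, and that case follows from resolution of singularities over the generic point of $W$.

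Let $j \colon U= C-S \to C$ be a dense open subset. For a semisimple local system $\mc{V}$ on $U$, put $h^i(\mc{V})= \dim H^i(C, j_* \mc{V})$. Writing $I_s$ for the inertia group at $s$, we have
\begin{equation}\label{euler}
2h^0(\mc{V})-h^1(\mc{V})= \rk \mc{V} \cdot \chi(U)+ \sum_{s \in S} \dim \mc{V}^{I_s}.
\end{equation}
\begin{thm}\label{isolation}
Let $L$ be an irreducible local system of rank $n$ on $U$, with determinant of finite order and quasi-unipotent local monodromies. Suppose that only finitely many irreducible local systems $\sigma$ of rank $n$ on $U$, up to isomorphism, satisfy both of the following conditions:
\begin{itemize}
\item $\sigma$ has the same determinant and the same local monodromies as $L$;
\item $h^0(r(\sigma) \otimes \mc{B})= h^0(r(L) \otimes \mc{B})$ for every representation $r$ of $\mr{GL}_n$ and every irreducible geometric local system $\mc{B}$ on $U$.
\end{itemize}
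Then $L$ is geometric.
\end{thm}
We first record the two consequences that we need.
\begin{cor}\label{end}
An irreducible local system $L$ on $U$ with determinant of finite order is geometric if $\End(L)$ is.
\end{cor}
\proof
The local monodromies of $L$ are quasi-unipotent, since those of $\End(L)$ are. If $\sigma$ is as in the theorem, then $\End(\sigma)$ contains each constituent of $\End(L)$ with the same multiplicity, so $\End(\sigma) \cong \End(L)$. For $\gamma \in \pi_1(U)$, this fixes the ratios of the eigenvalues of $\sigma(\gamma)$. Their product is also fixed, so $\tr \sigma(\gamma)$ takes finitely many values. The traces of finitely many $\gamma$ determine $\sigma$.
\endproof
\begin{cor}\label{rigid}
Let $\mf{g}$ be simple of type $D_4$, $F_4$ or $E_6$. Let $\mu \colon \pi_1(U) \to \Aut(\mf{g})$ have Zariski dense image and quasi-unipotent local monodromies. If $h^1(\Ad \mu)=0$, then $\Ad \mu$ is geometric.
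\end{cor}
\proof
In these types $\mf{g}$ does not occur in $\wedge^3 \mf{g}$.\footnote{The constituents under $\Aut(\mf{g})$ have dimensions $1, 105, 300, 350, 2520$ for $D_4$; $1, 324, 1053, 1274, 19448$ for $F_4$; and $1, 650, 2430, 2925, 70070$ for $E_6$. Compare \cite{deligne:exceptional}.} So if $\sigma$ is as in the theorem, with $L= \Ad \mu$, there is a non-zero map $\wedge^2 \sigma \to \sigma$, and every map $\wedge^3 \sigma \to \sigma$ vanishes. The first map therefore satisfies the Jacobi identity. As $\sigma$ is irreducible, the resulting Lie algebra $\mf{g}'$ is semisimple, and $\sigma= \Ad \mu'$ for some $\mu' \colon \pi_1(U) \to \Aut(\mf{g}')$.

There are finitely many possibilities for $\mf{g}'$. There are also finitely many for the local conjugacy classes of $\mu'$, since a conjugacy class of $\mr{GL}(\mf{g}')$ meets $\Aut(\mf{g}')$ in finitely many classes (\cite{richardson}). By (\ref{euler}), $h^1(\sigma)=0$. Hence the conjugation orbit of $\mu'$ is open in the variety of homomorphisms with these local classes, and that variety has finitely many open orbits.
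\endproof

The rest of this section proves Theorem \ref{isolation}. The idea of selecting automorphic forms by the poles of $L$-functions is Langlands' (\cite{langlands}). For the geometric reading of trace formulas compare \cite{frenkel-ngo} and \cite{deligne-flicker}. That an isolated local system should split off from a geometric object on the automorphic side is also the principle of \cite{faergeman}, whose results we do not use.

\subsection*{Step 1: finitely many conditions suffice}
We may shrink $U$, so we assume $|S| \geq 3$. After a twist of finite order we may assume that $\det L$ is trivial, and we may assume $n \geq 2$. Pull back the Legendre local system along a non-constant map $C \to \PP^1$ sending the ramification points of $L$ to $0$. This gives a geometric local system $\mc{E}$ of rank two, with non-trivial unipotent monodromy at those points. Shrinking again, we assume that $\mc{E}$ is defined on $U$.

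Let $r$ be a representation of $\mr{SL}_n$ and $\mc{B}$ an irreducible geometric local system on $U$. A \textit{test} is one of the following conditions on a semisimple $\mr{SL}_n$-local system $\sigma$:
\begin{itemize}
\item[(T0)] $h^0(r(\sigma) \otimes \mc{B})= h^0(r(L) \otimes \mc{B})$;
\item[(T1)] $h^1(r(\sigma) \otimes \mc{B})= h^1(r(L) \otimes \mc{B})$, imposed only when $h^0(r(L) \otimes \mc{B})=0$.
\end{itemize}
Suppose that $\sigma$ passes every test. It is irreducible, because $h^0(\End \sigma)=1$. We claim that it has the same local monodromies as $L$. Fix $s \in S$, $b \geq 0$ and a root of unity $\zeta$. Since $|S| \geq 3$, there is a character $\chi$ of finite order with monodromy $\zeta$ at $s$ such that, for $\mc{B}= \Sym^b \mc{E} \otimes \chi$, neither $\sigma \otimes \mc{B}$ nor $L \otimes \mc{B}$ has inertia invariants at any other point of $S$. By (T1) and (\ref{euler}),
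\[
\dim (\sigma \otimes \mc{B})^{I_s}= \dim (L \otimes \mc{B})^{I_s}.
\]
If $L$ is unramified at $s$, the case $b=0$, $\zeta=1$ shows that $\sigma$ is too. Otherwise these dimensions, as $b$ and $\zeta$ vary, determine the Jordan blocks whose eigenvalues are roots of unity. For $L$ those are all the blocks, and the claim follows.

By hypothesis, then, finitely many $\sigma$ pass every test. There are countably many tests, and each is a constructible condition on the variety of irreducible $\mr{SL}_n$-local systems. A decreasing sequence of infinite constructible subsets of a complex variety has infinite intersection. So some finite list of tests already defines a finite set $\Sigma \ni L$. We fix such a list. We include in it the test for irreducibility and, with each test (T1), the corresponding test (T0).

\subsection*{Step 2: spreading out}
The members of $\Sigma$, and the finitely many $\mc{B}$ in our list, are defined over a finitely generated ring. We can therefore choose a prime $\ell$ and an identification $\CC= \Qlb$ under which they are lisse $\ell$-adic sheaves. Their monodromy images are pro-$\mathbb{L}$ for some finite set of primes $\mathbb{L} \ni \ell$. Spread out $C$, $S$ and a point $u \in U(k)$ over a smooth finitely generated $\Z$-algebra $R \subset k$ in which $\mathbb{L}$ is invertible, so that $S \cup \{u\}$ becomes a union of disjoint sections. By \cite[XIII]{sga1}, the geometric fibres of $U_R$ all have the same maximal pro-$\mathbb{L}$ fundamental group $\Delta$, and $\pi_1(U_R)$ surjects onto $\Delta \rtimes \pi_1(\Spec R)$.

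Each $\mc{B}$ is generically a constituent of a sheaf defined over a finitely generated field, so it has finite orbit under $\pi_1(\Spec R)$. The common stabilizer of the $\mc{B}$ preserves the tests and so permutes $\Sigma$. After a finite \'etale extension of $R$, each of our irreducible representations $V$ of $\Delta$ is thus fixed by $\pi_1(\Spec R)$. This gives a continuous homomorphism $\pi_1(\Spec R) \to \mr{PGL}(V)$, which lifts to $\mr{SL}(V)$ on an open subgroup.\footnote{This is a standard descent argument; compare \cite{esnault-groechenig}.} Enlarging $R$ again, we obtain lisse extensions to $U_R$ of the $\mc{B}$, with determinant of finite order, and of the members of $\Sigma$, with trivial determinant.

From now on $\kappa$ is a finite field with $q$ elements and a map $R \to \kappa$. \textit{All implied constants are independent of $\kappa$.} On $U_\kappa$ our sheaves are tame and geometrically irreducible, hence pure of weight zero (\cite[VII.6]{lafforgue}). The specialization map onto the tame fundamental group of $U_{\bar{\kappa}}$ is surjective and respects inertia, so it preserves $h^0$ and $h^1$. Consequently the tame semisimple $\mr{SL}_n$-local systems on $U_{\bar{\kappa}}$ that pass our tests are exactly the reductions of the members of $\Sigma$.

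\subsection*{Step 3: automorphic forms}
Let $\Bun$ be the groupoid of $\mr{PGL}_n$-bundles on $C_\kappa$ trivialized along $S$, and give each $z \in \Bun$ the mass $|\Aut z|^{-1}$. Adelically, the level is maximal outside $S$ and is the first congruence subgroup at each point of $S$. For a closed point $v$ of $U_\kappa$ and a polynomial class function $r$ on $\mr{SL}_n$, the Satake isomorphism gives a Hecke operator $T_{v, r}$ on $L^2(\Bun)$. We need three facts.
\begin{itemize}
\item[(A1)] $L^2(\Bun)$ is a direct integral of joint eigenspaces. Each is indexed by a tame Weil sheaf of rank $n$ and trivial determinant on $U_\kappa$, of the form
\[
\sigma= \bigoplus_i \sigma_i \otimes \left( \Qlb(\tfrac{1-m_i}{2}) \oplus \Qlb(\tfrac{3-m_i}{2}) \oplus \cdots \oplus \Qlb(\tfrac{m_i-1}{2}) \right),
\]
with each $\sigma_i$ irreducible and pure of weight zero. On it, $T_{v,r}$ acts by $r(\sigma(\Fr_v))$. We call $\sigma$ \textit{tempered} if all $m_i=1$.
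\item[(A2)] Every irreducible tame $\sigma$ of rank $n$ and trivial determinant occurs discretely, and its eigenspace consists of cusp forms.
\item[(A3)] There is a quasi-projective $R$-scheme $Q$, carrying a family of $\mr{PGL}_n$-bundles on $C$ trivialized along $S$, such that for every $\kappa$ the image of $Q(\kappa)$ in $\Bun$ contains the support of every cusp form.
\end{itemize}
Facts (A1) and (A2) combine the spectral decomposition and the description of the residual spectrum (\cite{mw:book}, \cite{mw:residual}) with Lafforgue's theorem and its local-global compatibility (\cite[VI.9, VII.5]{lafforgue}). They also use that a representation of $\mr{GL}_n$ over a local field has vectors fixed by the first congruence subgroup exactly when its parameter is tame (\cite{abps}). Fact (A3) is Harder's theorem (\cite{harder}) in uniform form. A cusp form vanishes on a vector bundle having two consecutive Harder-Narasimhan slopes that differ by more than $2g(C)-2+|S|$, because its value there is a constant term. The remaining bundles of degree in $[0,n)$ form a bounded family, and we build $Q$ from a Quot scheme.

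Define $\delta_z \in L^2(\Bun)$ by $\langle \phi, \delta_z \rangle= \phi(z)$. Then $\| \delta_z \|^2= |\Aut z|$. As $Q$ is of finite type, there is a constant $c$ with
\begin{equation}\label{mass}
\sum_{z \in Q(\kappa)} \| \delta_z \|^2= O(q^c).
\end{equation}

\subsection*{Step 4: a Hecke operator that selects $\Sigma$}
Let $(r, \mc{B})$ occur in our list, and let $\psi^m r$ be the class function $g \mapsto \tr r(g^m)$. For $a \geq 1$ put
\[
P_a(r, \mc{B})= \sum_{\deg v \mid a} \deg v \cdot \tr \big( \Fr_v^{a/\deg v} \mid \mc{B} \big) \, T_{v, \psi^{a/\deg v} r}.
\]
Let $\sigma$ be tempered and $\mc{V}= r(\sigma) \otimes \mc{B}$. By the Grothendieck trace formula, the eigenvalue of $P_a(r, \mc{B})$ at $\sigma$ is
\[
p_a= \tr \big( \Fr^a \mid H^2_c(U_{\bar{\kappa}}, \mc{V}) \big)- \tr \big( \Fr^a \mid H^1_c(U_{\bar{\kappa}}, \mc{V}) \big),
\]
and the eigenvalue of $P_a(r^\vee, \mc{B}^\vee)$ is $\bar{p}_a$. Since $\mc{V}$ is tame, these cohomology groups have dimension at most some $M$ independent of $\kappa$ and $\sigma$. By \cite[1.8.1, 3.2.3]{weil2}, Frobenius has $h^0(\mc{V})$ eigenvalues on $H^2_c$, all of absolute value $q$. On $H^1_c$ it has $h^1(\mc{V})$ eigenvalues of absolute value $q^{1/2}$, and the others have absolute value at most $1$. Therefore, for $1 \leq a \leq M$ and up to an error $O(q^{-1/2})$:
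\begin{itemize}
\item the $q^{-a}p_a$ are the power sums of $h^0(\mc{V})$ numbers of absolute value one;
\item if $h^0(\mc{V})=0$, the $-q^{-a/2}p_a$ are the power sums of $h^1(\mc{V})$ such numbers.
\end{itemize}
Given at most $M$ numbers of absolute value one, with elementary symmetric functions $\epsilon_0=1, \epsilon_1, \ldots$, the quantity
\[
\Phi_m= |\epsilon_m|^2 \prod_{i=m+1}^M \left( 1-|\epsilon_i|^2 \right)
\]
is $1$ if there are exactly $m$ of them, and $0$ otherwise. It is a polynomial in the first $M$ power sums and their conjugates.

To each test we attach the Hecke operator obtained by substituting the normalized operators $P_a$ into $\Phi_m$, where $m$ is the value that the test prescribes. Let $\Theta_0$ be the product of these operators over the tests (T0), and $\Theta_1$ the product over the tests (T1). At a tempered $\sigma$, the eigenvalue of $\Theta_0$ is within $O(q^{-1/2})$ of the indicator function of passing the tests (T0). If $\sigma$ passes those, the same holds for $\Theta_1$ and the tests (T1). In any case the eigenvalue of $\Theta_1$ is $O(q^b)$ for a fixed integer $b \geq 0$.

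To remove the non-tempered spectrum we use the class function
\[
\varphi= \prod_{i \neq j} \left( 1-q^{-1} \alpha_i/\alpha_j \right),
\]
where the $\alpha_i$ are the eigenvalues of a matrix. By (A1), $T_{u, \varphi}$ vanishes at every non-tempered $\sigma$, and it is $1+O(q^{-1})$ at every tempered $\sigma$. Fix an integer $N>2c$ and put
\[
\Theta= T_{u, \varphi} \cdot \big( \Theta_0^{2b+1} \Theta_1 \big)^N.
\]
Its eigenvalue is $1+O(q^{-1/2})$ if $\sigma$ is geometrically a member of $\Sigma$. It is $O(q^{-N/2})$ at all other tempered $\sigma$, and zero on the rest of the spectrum.

For $x, y \in U(\kappa)$ such that $x, y, u$ are distinct, define
\[
J(x,y)= \sum_{z \in Q(\kappa)} \big\langle \Theta \, T_{x, \mr{std}} \, T_{y, \mr{std}^\vee} \, \delta_z, \delta_z \big\rangle.
\]
Write $t_{\mc{G}}$ for the trace function of a sheaf $\mc{G}$. By (\ref{mass}), uniformly in $x$ and $y$,
\begin{equation}\label{spectral}
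J(x,y)= \sum_{\sigma \in \Sigma} c_\sigma \, t_{\sigma \boxtimes \sigma^\vee}(x,y)+O(q^{-1/2}).
\end{equation}
Here $c_\sigma$ is a sum over the constant twists of $\sigma$ with trivial determinant. Each term is $1+O(q^{-1/2})$ times $\sum_z \| \mr{pr}\, \delta_z \|^2$, where $\mr{pr}$ projects onto the eigenspace of that twist. By (A2) there is a cusp form $\phi$ of norm one in the eigenspace of $L$, and by (A3) we have $\sum_{z \in Q(\kappa)} |\phi(z)|^2 \geq 1$. Hence
\begin{equation}\label{positive}
\mr{Re}\, c_L \geq 1/2 \qquad \text{for large } q.
\end{equation}

\subsection*{Step 5: the geometric side}
\begin{lemma}\label{geometricside}
There are constructible sheaves $\mc{K}_1, \ldots, \mc{K}_t$ on $U_R \times_R U_R$, whose restrictions to a dense open subset of $U \times_k U$ are geometric, such that for every $\kappa$ the function $J$ is a linear combination of the $t_{\mc{K}_i}$. The coefficients may depend on $\kappa$.
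\end{lemma}
\proof
The operator $\Theta$ is a fixed polynomial in $q^{-1/2}$, the operators $P_a$, and Hecke operators at $u$. Multiply out, and sort the terms according to which closed points coincide with one another or with $x$, $y$ or $u$. Express traces of powers of Frobenius on $\mc{B}$ through traces of Frobenius on Schur functors of $\mc{B}$. Finally, expand each $T_{v,r}$ in the double coset operators $\mathbf{1}_{v, \lambda}$; the coefficients depend only on $q$ and $\deg v$. We find that $\Theta T_{x, \mr{std}} T_{y, \mr{std}^\vee}$ is a linear combination of finitely many operators
\[
t_{\mc{F}}(x)\, t_{\mc{F}'}(y)\, \mathbf{1}_{x, \lambda} \mathbf{1}_{y, \lambda'} \mathbf{1}_{u, \lambda''} \sum_{v_1, \ldots, v_m} \ \prod_{i=1}^m \tr(\Fr_{v_i} \mid \mc{F}_i) \, \mathbf{1}_{v_i, \lambda_i}.
\]
The sum is over distinct closed points $v_i \notin \{x,y,u\}$ of given degrees $d_i$. The sheaves $\mc{F}, \mc{F}', \mc{F}_i$ are tensor constructions on the $\mc{B}$. The sheaves, coweights and degrees that occur do not depend on $\kappa$.

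Fix one such operator. If $\mathbf{1}$ is a product of double coset operators at distinct points, then $\langle \mathbf{1} \delta_z, \delta_z \rangle$ counts the automorphisms of $z$ away from those points that have the prescribed relative positions at them. Accordingly, let $Z$ be the reduced $R$-scheme that parametrizes
\begin{itemize}
\item a point $z$ of $Q$;
\item pairwise distinct points $x$, $y$ and $x_{i,a}$ of $U-\{u\}$, for $1 \leq i \leq m$ and $a \in \Z/d_i$;
\item an automorphism of the bundle $z$ away from these points and $u$, compatible with the trivialization along $S$, and of relative position $\lambda, \lambda', \lambda'', \lambda_i$ at $x, y, u, x_{i,a}$ respectively.
\end{itemize}
The poles of the automorphism are bounded, so $Z$ is quasi-projective. Let $g \colon Z \to U_R \times_R U_R$ record $(x,y)$. Let $\mc{F}_Z$ be the tensor product of the pull-backs of $\mc{F}$, $\mc{F}'$ and $\mc{F}_i$ along $x$, $y$ and all the $x_{i,a}$. The shift $a \mapsto a+1$ defines an automorphism $w$ of finite order of $(Z, \mc{F}_Z)$ commuting with $g$.

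A fixed point of $w \circ \Fr$ in $g^{-1}(x,y)$ consists of a point of $Q(\kappa)$, closed points $v_i$ each with a chosen geometric point, and an automorphism defined over $\kappa$. Apply the trace formula to the twist of this fibre by $w$. It shows that $\prod d_i$ times the contribution of our operator to $J(x,y)$ is
\[
\sum_b (-1)^b \tr \big( w \circ \Fr \mid (\mr{R}^b g_! \mc{F}_Z)_{(x,y)} \big).
\]
We take the $\mc{K}_i$ to be the eigensheaves of $w$ on the $\mr{R}^b g_! \mc{F}_Z$. They are generically geometric by (G3).
\endproof

\subsection*{Step 6: comparison}
Choose a dense open $W \subset U_R \times_R U_R$, on which $x,y,u$ are distinct and all the $\mc{K}_i$ are lisse. After localizing $R$, the sheaf $(L \boxtimes L^\vee) \oplus \bigoplus \mc{K}_i$ has the same monodromy image on all geometric fibres of $W$ (\cite[8.18.2]{katz:esde}). Fix a closed point of $\Spec R$ and a sufficiently large finite extension $\kappa_0$ of its residue field.

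The $\mc{K}_i$ are mixed (\cite[3.3.1]{weil2}). So there are geometrically irreducible, pairwise geometrically non-isomorphic Weil sheaves $\mc{G}_a$ of weight zero on $W_{\kappa_0}$, finite in number, such that each constituent of each $\mc{K}_i$ is a constant twist of some $\mc{G}_a$. We may include among them the $\sigma \boxtimes \sigma^\vee$ for $\sigma \in \Sigma$. For every finite extension $\kappa/\kappa_0$, Lemma \ref{geometricside} gives $J= \sum d_a t_{\mc{G}_a}$ on $W(\kappa)$, where $d_a=0$ unless $\mc{G}_a$ occurs geometrically in some $\mc{K}_i$. By \cite[3.3.1]{weil2} again,
\[
q^{-2} \sum_{W(\kappa)} t_{\mc{G}_a} \overline{t_{\mc{G}_b}} \longrightarrow \delta_{ab} \qquad \text{as } [\kappa: \kappa_0] \to \infty.
\]
Comparing with (\ref{spectral}), we see that the coefficient $d_a$ of $L \boxtimes L^\vee$ is $c_L+o(1)$. By (\ref{positive}) it is non-zero for large $\kappa$.

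Thus $L \boxtimes L^\vee$ is a constituent of some $\mc{K}_i$ on $W_{\bar{\kappa}_0}$, and therefore also on $W_k$. Restricting to $U \times \{y\}$ for a general $y \in U(k)$, we conclude that $L$ is geometric. This proves Theorem \ref{isolation}. \qed

\section{Rigid local systems with monodromy group $\Aut(\mf{g})$}\label{models}
Let $\mf{g}$ be a simple Lie algebra. Put $A= \Aut(\mf{g})$, $G=A^0$ and $O=A/G$. An $A$-local system $\mu$ on an open subset of $\PP^1$ determines an $O$-cover $Y \to \PP^1$, with $Y$ smooth and projective. We call it the \textit{component cover} of $\mu$.
\begin{prop}\label{model}
For every simple $\mf{g}$ there is an $A$-local system $\mu$ on an open subset of $\PP^1_k$ such that $\mu$ has Zariski dense monodromy, $\Ad \mu$ is geometric, and the component cover has genus zero.
\end{prop}
By (G2) we may work with complex coefficients. Most types can be taken from the literature, and three will be constructed by hand with the help of the following lemma. For a coset $G\delta$ in $A$, let $r_\delta$ be the rank of the fixed group of its pinned automorphism.
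\begin{lemma}\label{tuples}
Let $\mf{g}$ be of type $D_4$, $F_4$ or $E_6$. Let $g_1, \ldots, g_m \in A$ be quasi-unipotent, not all of finite order, with product in $G\delta$. Suppose that they generate a Zariski dense subgroup of $A$, and that their $G$-conjugacy classes $\mc{O}_i$ satisfy
\[
\sum_i \dim \mc{O}_i= \dim G+r_\delta.
\]
Then there is an $A$-local system $\mu$ on $\PP^1_k$ minus $m+1$ points, with local monodromy in $\mc{O}_i$ at the first $m$ points, such that $\mu$ has dense monodromy and $\Ad \mu$ is geometric.
\end{lemma}
\proof
Any tuple in $\prod \mc{O}_i$ generates an infinite group that surjects onto $O$. This group is therefore dense exactly when it acts irreducibly on $\mf{g}$, which is an open condition. At such a tuple $\mf{g}$ has no coinvariants, so the product map $\prod \mc{O}_i \to G\delta$ has surjective differential. The products of these tuples thus fill out a non-empty open subset of $G\delta$.

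Take $\delta$ pinned, preserving a maximal torus $T$. A general element of $G\delta$ is conjugate to $t\delta$ with $t \in (T^\delta)^0$, and its centralizer has dimension $r_\delta$. Torsion points are dense in $(T^\delta)^0$, so we may choose a tuple generating a dense subgroup whose product has finite order and centralizer of dimension $r_\delta$. For the associated local system, (\ref{euler}) gives
\[
h^1(\Ad \mu)= \sum_i \dim \mc{O}_i+(\dim G-r_\delta)-2 \dim G=0.
\]
Now apply Corollary \ref{rigid}.
\endproof

\proof[Proof of Proposition \ref{model}]
\textit{Classical types other than $D_4$.} Let $\mc{H}(a;b)$ be the irreducible hypergeometric local system of rank $n \geq 3$ attached to disjoint multisets $a, b$ of roots of unity. Its local monodromy has eigenvalues $a$ at $0$ and $b^{-1}$ at $\infty$, with one Jordan block for each eigenvalue, and is a pseudo-reflection at $1$. These data determine it, and it is geometric (\cite[8.4.1]{katz:rls}). In our examples $a$ contains $1$ at least $n-1$ times. The connected monodromy group then contains a unipotent element with a Jordan block of size greater than $n/2$, so by Clifford theory it acts irreducibly. Hence \cite[Theorem 6.5]{beukers-heckman} applies and computes the monodromy group. Let $\zeta$ be a primitive cube root of unity, and use exponents to denote multiplicities.
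\begin{itemize}
\item For $a=(1^n)$ and $b=((-1)^n)$, the group is $\mr{Sp}_n$ if $n$ is even and $\mr{O}_n$ if $n$ is odd. This settles types $B$ and $C$, including $A_1$.
\item For $n=2m$, $a=(1^{n-1}, -1)$ and $b=(\zeta^m, \bar{\zeta}^m)$, the group is $\mr{O}_{2m}$. The determinant is ramified only at $0$ and $1$. This settles $D_m$ for $m \geq 5$.
\item For $a=(1^{n-1}, \zeta)$ and $b=-a$, the group contains $\mr{SL}_n$.
\end{itemize}
In the last case let $\iota(t)=1/t$. Comparing local monodromies shows that $\iota^* \mc{H}$ is the twist of $\mc{H}^\vee$ by the quadratic Kummer character. This gives an outer isomorphism $\iota^* \mf{sl}(\mc{H}) \cong \mf{sl}(\mc{H})$ of local systems of Lie algebras. It is a descent datum, since $\mf{sl}(\mc{H})$ has no non-trivial automorphisms. The descended local system on an open subset of $\PP^1/\iota$ has monodromy group $\Aut(\mf{sl}_n)$ and component cover $\PP^1 \to \PP^1/\iota$. This settles $A_{n-1}$.

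\smallskip
\textit{Types $G_2$, $E_7$, $E_8$.} Here $O$ is trivial. Yun constructs $G$-local systems on $\PP^1-\{0,1,\infty\}$ with dense monodromy, and realizes a faithful representation of each in the compactly supported cohomology of an explicit family of varieties (\cite[Main Theorem and \S1.4]{yun}).

\smallskip
\textit{Types $F_4$ and $E_6$.}\footnote{Triples of a similar shape appear in \cite{yun} and \cite{gly}.} Let $W$ be a symplectic space with form $\omega$ and symplectic basis $x_1, x_2, x_3, x_1', x_2', x_3'$. We use the standard decomposition
\[
\mf{g}= \mf{l} \oplus \mf{sl}_2 \oplus (E \otimes \CC^2).
\]
In type $F_4$, $\mf{l}= \mf{sp}(W)$ and $E= \wedge^3_0 W$ is the primitive part of $\wedge^3 W$. In type $E_6$, $\mf{l}= \mf{sl}(W)$ and $E= \wedge^3 W$. Let $T$ be the diagonal maximal torus. We define an involution $s \in A$ normalizing $T$, and we let $D$ be the largest subtorus of $T$ that $s$ inverts.
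\begin{itemize}
\item In type $F_4$, let $s \in \mr{Sp}(W)$ exchange $x_1$ with $x_2$ and $x_1'$ with $x_2'$, and negate $x_3$ and $x_3'$. Its fixed algebra has dimension $13+3+2 \cdot 10=36$, so is of type $B_4$. The torus $D$ acts on $x_1, x_2, x_3$ by $(a, a^{-1}, 1)$.
\item In type $E_6$, let $s$ be the outer involution with fixed algebra $\mf{sp}(W) \oplus \mf{sl}_2 \oplus (\wedge^3_0 W \otimes \CC^2)$, of type $F_4$. The torus $D$ acts on both $x_i$ and $x_i'$ by $a_i$, where $a_1a_2a_3=1$.
\end{itemize}
Let $v=x_1-x_2+x_3$, and let $e \in \mf{sp}(W)$ be the map $w \mapsto \omega(v,w)v$. It is a long root element of $\mf{g}^s$. For a $T$-weight vector $p \in \CC^2$, put
\[
X=(x_1 \wedge x_2 \wedge x_3') \otimes p, \qquad X'=(x_1 \wedge x_2 \wedge x_3) \otimes p.
\]
In both types $X$ lies in $\mf{g}^s$ and $X'$ is fixed by $D$. Moreover $[X,e]= \pm X'$ and $[X,X']=0$. So $e'= \exp(\ad X)e=e \pm X'$ is again a long root element of $\mf{g}^s$.

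Let $\theta$ be a Chevalley involution inverting $T$, take $t \in D$ very general, and set
\[
g_1=t\theta, \qquad g_2=s \exp(\ad e').
\]
The class of $g_1$ has the dimension of a Borel subgroup, namely $28$ or $42$. The class of $g_2$ has dimension $16+12=28$ in type $F_4$, and $26+16=42$ in type $E_6$. The product $g_1g_2$ lies in $G$, and the sum of the two dimensions is $\dim G+ \rk G$.

Let $H$ be the Zariski closure of the group generated by $g_1$ and $g_2$, with Lie algebra $\mf{h}$. By Jordan decomposition, $s \in H$ and $e' \in \mf{h}$. Next, $(g_1s)^2=t^2(\theta s)^2$ with $(\theta s)^2 \in T$. As $t$ is very general, it follows that $D \subset H$, and so $\theta \in H$. Hence $\mf{h}$ contains the components of $e'$ of non-trivial $D$-weight, which are the same as those of $e$.

These components are root vectors of $\mf{l}$. In type $F_4$ they are multiples of $x_1^2$, $x_1x_3$, $x_2x_3$ and $x_2^2$ in $\Sym^2 W= \mf{sp}(W)$. In type $E_6$ they are multiples of the six matrix units $x_j' \mapsto x_i$ with $i \neq j$. Applying $\theta$ gives the opposite root vectors, and in both types these together generate $\mf{l}$. Therefore $\mf{h}$ contains $e$, then $X'$, then $E \otimes p$, and, applying $\theta$ once more, all of $E \otimes \CC^2$. So $H=A$, and Lemma \ref{tuples} applies. The component cover is trivial for $F_4$. For $E_6$ it is a double cover with two branch points.

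\smallskip
\textit{Type $D_4$.} Let the pinned automorphism group $\mf{S}_3$ be generated by an involution $s$ and an element $\tau$ of order three. It centralizes a subgroup $G_2$, and hence the long root subgroup $\mr{SL}(V) \subset G_2$, where $\dim V=3$. Write the vector representation as $V \oplus V^* \oplus \CC l_+ \oplus \CC l_-$, with $l_\pm$ isotropic and $\langle l_+, l_- \rangle=-2$. Identifying $\mf{g}$ with its exterior square, we have
\[
\mf{g}= \mf{sl}(V) \oplus \mr{Lie}(D) \oplus \bigoplus_{i=1}^3 (V_i \oplus V_i^*), \qquad V_1=V \wedge l_+, \quad V_2=V \wedge l_-, \quad V_3= \wedge^2 V^*.
\]
Here $D$ is the connected centralizer of $\mr{SL}(V)$, a torus of dimension two, and the $V_i$ and $V_i^*$ are its six non-trivial weight spaces. The group $\mf{S}_3$ acts on $\mr{Lie}(D)$ by its reflection representation. It permutes the $V_i \cong V$ transitively by isomorphisms of $\mr{SL}(V)$-modules.

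Choose dual bases $x_i$, $x_i^*$, and let
\[
e=(x_1+x_2^*+l_+) \wedge (x_2+x_1^*+l_-).
\]
The two factors span an isotropic plane, so $e$ is a long root element. Take $t \in D$ very general and set
\[
g_1=s, \qquad g_2=t\tau, \qquad g_3= \exp(\ad e).
\]
Since $\tau$ has no fixed vectors in $\mr{Lie}(D)$, the element $g_2$ is conjugate to $\tau$. The classes have dimensions $7$, $14$ and $10$. Their sum is $28+3$, and the product $g_1g_2g_3$ lies in the coset of a transposition, for which $r_\delta=3$.

Define $H$ and $\mf{h}$ as before. The element $g_2 \cdot s g_2 s^{-1}=t \cdot (\tau s)(t)$ is a very general point of a one-dimensional subtorus of $D$, and the $\tau$-conjugates of that subtorus generate $D$. So $H$ contains $D$ and $\tau$, and $\mf{h}$ contains the components of $e$ in $V_1, V_2, V_3$. Up to scalars these are $x_2$, $x_1$ and $x_3$. Transporting them by $\tau$ shows that $\mf{h}$ contains every $V_i$, and the $V_i$ generate $\mf{g}$. So $H=A$, and Lemma \ref{tuples} applies. The component cover is an $\mf{S}_3$-cover with three branch points, of indices $2, 3, 2$, so it has genus zero.
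\endproof

\section{The main result}\label{mainsection}
We return to $\Qb$-coefficients. We will solve embedding problems with some control on ramification, which is what freeness requires.
\begin{prop}\label{solve}
Let $\tH \to H$ be a surjection of groups in $\mc{C}$, with kernel $N$, and let $\rho \colon \Pi_K \to H$ be a surjection. Let $Z \subset C(k)$ be a set with infinite complement that contains the ramification points of $\rho$. Then $\rho$ has a surjective lift $\tilde{\rho} \colon \Pi_K \to \tH$ such that $N$ is generated, as a closed normal subgroup of $\tH$, by the images of the inertia groups at points outside $Z$.
\end{prop}
\proof
The assertion is transitive in towers: at each stage one adds to $Z$ the finitely many new ramification points. The radical of $N$ is unipotent, so $N^0/R_u(N)$ is semisimple. Let $N_1$ be the preimage in $N^0$ of its centre. Using the chain $N_1 \subset N^0 \subset N$, and breaking $N^0/N_1$ into minimal normal subgroups, we reduce to the following two cases.

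\smallskip
\textit{Case 1: $N^0$ is unipotent.} Choose $n_1, \ldots, n_m \in N(\Qb)$ generating a dense subgroup of $N$. Let $U$ be an affine open set on which $\rho$ is defined, and remove from it points $t_1, \ldots, t_m \notin Z$ to obtain $U'$. Then $\pi_1(U')$ is the free product of a free group mapping isomorphically to $\pi_1(U)$ and the free group on inertia generators $\gamma_i$ at the $t_i$. Lift $\rho$ arbitrarily on the first factor, and send $\gamma_i$ to $n_i$. The resulting $\tilde{\rho}$ has dense image and the required inertia. It remains to show that it is geometric.

By (G1) we may pass to the finite \'etale cover on which the monodromy group is $\tH^0$. It suffices to treat an irreducible representation $V$ of $\tH^0$. Such a $V$ factors through the semisimple group $\tH^0/R_u(\tH)$, so $\det V$ is trivial. The image of $N \cap \tH^0$ in that group is finite and normal, hence central. Therefore $\End(V)$ is a representation of $H^0$, and its local system is geometric. By Corollary \ref{end}, so is that of $V$.

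\smallskip
\textit{Case 2: $N=G^d$, where $G$ is simple adjoint and $\tH$ permutes the factors transitively.} Let $\mf{g}= \mr{Lie}(G)$, and let $A$, $O$, $\mu$ and $Y$ be as in \S\ref{models}. Conjugation on $N$ identifies
\[
\tH= \Aut(N) \times_{\Out(N)} H, \qquad \Aut(N)=A^d \rtimes \mf{S}_d, \qquad \Out(N)=O^d \rtimes \mf{S}_d.
\]
The homomorphism $\Pi_K \to \Out(N)$ induced by $\rho$ amounts to a connected cover $\nu \colon C' \to C$ of degree $d$, together with an $O$-torsor $P$ over $K'=k(C')$. Both are unramified above the complement of $Z$. Suppose that $\mu'$ is an $A$-local system on an open subset of $C'$ whose $O$-torsor of components is isomorphic to $P$. Then $\nu_* \Ad \mu'$ is a local system of Lie algebras with fibre $\mr{Lie}(N)$, and it defines a lift $\tilde{\rho}$ of $\rho$. This lift is geometric if $\Ad \mu'$ is. We will obtain $\mu'$ by pulling back $\mu$.

Let $Y^P$ be the twist of $Y_{K'}$ by $P$. It has genus zero, so by Tsen's theorem it is isomorphic to $\PP^1_{K'}$. A $K'$-point of $Y^P$ is an $O$-equivariant map $P \to Y$. It descends to a map $f \colon C' \to Y/O= \PP^1$, and if $f$ is non-constant then the torsor of components of $f^* \mu$ is $P$.

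The pull-back of $\mu$ to $Y$ is a $G$-local system with dense monodromy. Since $Y$ is simply connected, it has non-trivial local monodromy $\gamma \in G$ at some point $y_1$. Let $y_2$ be a point at which it is unramified. Choose $t \in C(k)-Z$, with preimages $t_1, \ldots, t_d$ in $C'$. Over the completion $K'_{t_i}$ the torsor $P$ is trivial, so we may identify $Y^P(K'_{t_i})$ with $Y(K'_{t_i})$. By weak approximation on $\PP^1_{K'}$, there is a $K'$-point of $Y^P$ that
\begin{itemize}
\item maps the formal disc at $t_1$ isomorphically onto the formal disc at $y_1$;
\item reduces to $y_2$ at each of $t_2, \ldots, t_d$.
\end{itemize}
The associated $f$ is non-constant. Put $\mu'=f^* \mu$, so that $\tilde{\rho}$ is geometric.

After renumbering the factors of $N$, a generator of inertia at $t$ maps to $(\gamma', 1, \ldots, 1)$ with $\gamma' \neq 1$. Because $f$ is finite, the monodromy group of $\mu'$ contains $G$. The closure of the image of $\tilde{\rho}$ therefore contains $(g \gamma' g^{-1}, 1, \ldots, 1)$ for every $g \in G$. As $G$ is simple, it contains the first factor of $N$, and by transitivity all of $N$. Thus $\tilde{\rho}$ is surjective, and the inertia at $t$ generates $N$ as a normal subgroup.
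\endproof

\proof[Proof of Theorem \ref{main}]
The first assertion is contained in Proposition \ref{solve}. For the second we use the following theorem of Wibmer (\cite[Theorem 3.42, with the equivalent forms of saturation in \S3]{wibmer}). The \textit{rank} of a pro-algebraic group is the least cardinality of a directed system of algebraic groups of which it is the limit. Let $\mc{C}$ be a class of algebraic groups over $\Qb$ that is closed under quotients and subdirect products, and let $\Gamma$ be a pro-$\mc{C}$ group of infinite rank. Then $\Gamma$ is free on a set of that cardinality if the following holds: for every surjection $\tH \to H$ of pro-$\mc{C}$ groups with algebraic kernel and $\mr{rank}(H)< \mr{rank}(\Gamma)$, every surjection $\Gamma \to H$ has a surjective lift.

Our class $\mc{C}$ is closed under these operations, since a surjection maps the radical onto the radical. The rank of $\Pi_K$ is at most $|k|$, since $C$ has $|k|$ open subsets and each carries countably many $\Qb$-local systems. It is at least $|k|$, since $K$ has $|k|$ quadratic extensions.

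Now let $\tH \to H$ be as in Wibmer's theorem, with kernel $N$, and let $\rho \colon \Pi_K \to H$ be surjective. Let $Z$ be the set of points at which some algebraic quotient of $\rho$ ramifies. As $\mr{rank}(H)<|k|$, we have $|Z|<|k|$, so $Z$ has infinite complement. Choose an algebraic quotient $\tH_0$ of $\tH$ into which $N$ injects, and put $H_0= \tH_0/N$. Then $\tH= \tH_0 \times_{H_0} H$. Proposition \ref{solve}, applied to $\tH_0 \to H_0$ and $Z$, gives a surjection $\Pi_K \to \tH_0$. Together with $\rho$ it defines a lift $\tilde{\rho} \colon \Pi_K \to \tH$.

Let $I$ be the image of $\tilde{\rho}$. It surjects onto $\tH_0$, so $I \cap N$ is normal in $\tH_0$. The inertia groups at points outside $Z$ die in $H$, so their images lie in $I \cap N$. They generate $N$ as a closed normal subgroup of $\tH_0$. Hence $N \subset I$, and $\tilde{\rho}$ is surjective.
\endproof

\proof[Proof of Corollary \ref{structure}]
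The first two assertions are immediate. By (G1), the open subgroups of $\Pi_K$ are the groups $\Pi_{K'}$ for $K'/K$ finite. A surjection from $\Pi_K^0$ onto a semisimple group extends to some $\Pi_{K'}$, and by the theorem for $K'$ it lifts to the simply connected cover. The maximal reductive quotient of $\Pi_K^0$ is therefore a product of simply connected almost simple groups. It has at most $|k|$ factors, since $\Pi_K$ has rank $|k|$. If $G$ is almost simple, then a product of $|k|$ copies of $G$ is a quotient of $\Pi_K$: send disjoint finite subsets of a basis to generators of dense subgroups of the factors. So each type occurs $|k|$ times.
\endproof

We end by returning to the examples of \cite{patrikis1}, and by indicating what the method does not give.
\begin{eg}
The Dwork family of degree $n$, for $n$ even, yields a geometric local system with monodromy group $\mr{SO}_{n-1}$. Patrikis constructs its spin lift for $n=6$, and asks about $n \geq 8$ (\cite[\S3]{patrikis1}). These local systems are rigid, and so fall within the scope of \cite{faergeman}. Case 1 of the proof of Proposition \ref{solve} shows that rigidity plays no role: every spin lift of every geometric special orthogonal local system on a curve is geometric.

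Case 2 gives statements of a different kind. For instance, any $\mf{S}_3$-extension of $K$ is the field cut out by the component group of a geometric local system with monodromy group $\mr{Spin}_8 \rtimes \mf{S}_3$. This local system can moreover be chosen so that its connected monodromy is independent of that of any finitely many given ones.
\end{eg}
\begin{rmk}\label{limits}
The theorem is special to function fields in one variable. In higher dimension the Brauer group already obstructs finite embedding problems. The theorem also does not determine the motivic Galois group of $k$. A geometric local system $L$ is only known to occur in a family of motives as $L \otimes M$ for some multiplicity space $M$, and our argument does not split $M$ off motivically. For this reason Serre's question over $\Qb$, and the conjecture of \cite{patrikis1} for an arbitrary motive over a number field, are not settled here.
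\end{rmk}

\end{document}
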